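\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,total={6.3in,8.9in}]{geometry}
\usepackage{mathptmx,amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\loss}{\operatorname{loss}}

\title{Subspace Designs and Lossless Rank Extractors\\ over Every Finite Field via Selection Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study explicit families of codimension-$r$ subspaces of $\FF_q^k$ that have small average intersection with every $r$-dimensional subspace. Cohen, Doron and Goldgraber recently achieved average intersection $(1/q+\gamma)r$ over every finite field, with $O_{q,\gamma}(k)$ subspaces. We achieve $\gamma r+1/(q-1)$, again with $O_{q,\gamma}(k)$ subspaces. An additive term of order $1/q$ is unavoidable.

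Our method also gives lossless objects with no condition on the field. We construct lossless rank dispersers of size $k\cdot r^{O(1)}$, and lossless rank extractors of size $k\cdot r^{O(\log\log r)}$ whose success probability is arbitrarily close to that of a random matrix. Polynomial-size dispersers were previously known only for $q>r$. As applications, we obtain strong $s$-blocking sets of size $s^{O(1)}kq^s$ over every field, and $(m,s)$-universal sets of size $2^ss^{O(1)}\log m$.

The construction is a linear-algebraic version of the Ajtai--Koml\'os--Szemer\'edi network, in which dimension expanders provide the approximate halvers.
\end{abstract}

\tableofcontents

\section{Introduction}

A random $r\times k$ matrix over $\FF_q$ maps a fixed $r$-dimensional subspace onto $\FF_q^r$ with constant probability, and loses $O(1/q)$ dimensions on average. A basic task in linear-algebraic pseudorandomness is to reproduce this behavior with a short explicit list of matrices. Such lists are used in affine extractors \cite{GR08}, identity testing \cite{FS12}, list decoding \cite{GX13,GK16} and finite geometry \cite{FS16,GRSZ26}. Over large fields the polynomial method solves the problem. This paper concerns small fields, and $\FF_2$ in particular.

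Throughout, collections may contain repetitions, and probabilities refer to a uniformly random member. A collection is \emph{explicit} if it can be listed deterministically in time polynomial in $q$, the ambient dimension and its size.

\paragraph{Subspace designs.} Our main object was introduced by Guruswami and Xing \cite{GX13}.

\begin{definition}[Subspace design]
Subspaces $H_1,\dots,H_n\le\FF_q^k$ of codimension at most $t$ form an \emph{$(r,A)$-strong subspace design} if $\sum_i\dim(W\cap H_i)\le A$ for every $r$-dimensional $W\le\FF_q^k$.
\end{definition}

We work in the extremal case $t=r$, and want both $n$ and the average intersection $A/n$ to be small. The designs of Guruswami and Kopparty \cite{GK16} need $q>k$, and those of Guruswami, Xing and Yuan \cite{GXY18} also need $q$ to grow with $k$ when $t=O(r)$. The constant-alphabet designs of Goyal, Guruswami and Hsieh \cite{GGH26} and of Liu \cite{Liu26} have $t>r$. Guo, Raj, Shangguan and Zhang \cite{GRSZ26} obtain strong designs with $t=r$ for $q\ge\poly(r)$.

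The best previous result for a fixed field is the main theorem of Cohen, Doron and Goldgraber \cite[Theorem~1.2]{CDG26}. It gives $n=O(q^3k/\gamma^5)$ subspaces such that every $W$ of dimension $s\le r$ satisfies
\begin{equation}\label{eq:cdg}
\EE_H\dim(W\cap H)\le(1/q+\gamma)s.
\end{equation}
Over $\FF_2$, this bound allows half of the dimension to be lost however small $\gamma$ is. We remove the term $s/q$.

\begin{theorem}\label{thm:design}
Let $q$ be a prime power, $0<\gamma\le1/2$ and $1\le r\le k$. There is an explicit collection of
\[
n\le q^3k\cdot2^{O(\log^2(1/\gamma))}
\]
subspaces of $\FF_q^k$, each of codimension at most $r$, such that every $W\le\FF_q^k$ of dimension $s\le r$ satisfies
\[
\EE_H\dim(W\cap H)\le\gamma s+\frac{q^{s-r}}{q-1}.
\]
\end{theorem}

For fixed $q$ and $\gamma$ we keep $n=O(k)$ and $A=O(rk)$, while $A/n$ drops from $(1/q+\gamma)r$ to $\gamma r+O(1/q)$. Taking $\gamma=\eta/r$ with $\eta$ a small constant gives $A/n\le1/(q-1)+\eta$ with $n\le q^3k\,(2r)^{O(\log 2r)}$.

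The additive term is needed. The fraction of $r$-dimensional subspaces that meet a fixed subspace of codimension $r<k$ trivially is
\begin{equation}\label{eq:random}
\prod_{i=1}^r\frac{1-q^{-i}}{1-q^{-(k-r+i)}}\le\frac q{q+1}.
\end{equation}
Hence every design with $t=r<k$ has $A/n\ge1/(q+1)$.

\paragraph{Lossy rank condensers.} A collection of $r\times k$ matrices is an \emph{$(r,\eps,\delta)$-lossy rank condenser} if $\Pr_E[\dim EW<(1-\eps)r]\le\delta$ for every $r$-dimensional $W$; see \cite{FG15,CDG26}. The condensers of \cite{CDG26} require $\eps\delta>1/q$. Theorem~\ref{thm:design} gives condensers of size $O(k)$ for every fixed $q$, $\eps$ and $\delta$, as soon as $r\ge2/((q-1)\eps\delta)$ (Corollary~\ref{cor:lossy}).

\paragraph{Lossless rank extractors.} Let $p_q=\prod_{i\ge1}(1-q^{-i})$, so that $p_q>0.28$ for all $q$.

\begin{definition}[Lossless rank extractor and disperser]
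A collection of matrices in $\FF_q^{r\times k}$ is an \emph{$(r,\delta)$-lossless rank extractor} if $\Pr_E[\dim EW<r]\le\delta$ for every $r$-dimensional $W\le\FF_q^k$. It is an \emph{$r$-lossless rank disperser} if every such $W$ has $\dim EW=r$ for some member $E$.
\end{definition}

The extractors of \cite{CDG26} need $q>r/\delta$, and their dispersers, of size $O(r^5kq^8)$, need $q>r$. Over $\FF_2$, the dispersers of \cite{GRSZ26} have size $2^{O(r\log\log r)}k$, and that paper leaves the construction of extractors open. Repeated extraction with fresh seeds, as in \cite{WZ99,RRV02}, leads to quasipolynomial sizes, with at least $\log^2r$ in the exponent. We prove the following.

\begin{theorem}\label{thm:lossless}
For every prime power $q$ and all $1\le r\le k$, there exist
\begin{enumerate}
\item an explicit $r$-lossless rank disperser of size $k\cdot(2r)^{O(1)}$;
\item for every $\eta>0$, an explicit $(r,1-p_q+\eta)$-lossless rank extractor of size $k\cdot(2r)^{O_\eta(\log\log4r)}$.
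\end{enumerate}
The implied constants do not depend on $q$.
\end{theorem}

The constant $p_q$ is optimal, since the product in \eqref{eq:random} tends to $p_q$ as $r$ and $k-r$ grow.

\paragraph{Strong blocking sets.} The dispersers give explicit strong $s$-blocking sets in $\operatorname{PG}(k-1,q)$ of size $(2s)^{O(1)}kq^s$ for every $q$. This is optimal up to the polynomial in $s$. For fixed $q$, the previous bound was $kq^{(2+o(1))s}$ \cite{GRSZ26}. They also give explicit $(m,s)$-universal sets in which the factor $s^{O(\log s)}$ of Naor, Schulman and Srinivasan \cite{NSS95} is replaced by $s^{O(1)}$. See Sections~\ref{sec:blocking} and~\ref{sec:universal}.

\medskip
We do not obtain polynomial dependence on $1/\gamma$ in Theorem~\ref{thm:design}, or on $r$ in the second part of Theorem~\ref{thm:lossless}. Our exponents are large and unspecified, so the bounds of \cite{GRSZ26,CDG26} can be smaller in the ranges where they apply.

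\subsection{Proof technique}

We first use the algebraic-geometric designs of \cite{CDG26}, over an extension field, to reduce the ambient dimension to a function of $r$ and the error. This accounts for the linear dependence on $k$. After padding, the remaining task is as follows. We are given an unknown $N$-dimensional subspace $W\le\FF_q^{2N}$, and want a change of basis after which $W$ projects onto the first $N$ coordinates.

\paragraph{Sorting the pivots.} Mark a coordinate with $1$ if, as a function on $W$, it is independent of the coordinates before it, and with $0$ otherwise. There are $N$ ones, and we want all of them in the left half. An invertible map applied to an interval of coordinates moves marks only within that interval. So we can imitate a comparator network, as long as every operation acts on an interval.

\paragraph{Approximate halvers.} We need a short list of matrices, most of which push nearly all the ones of an interval to its left end. We call these \emph{mixers}. Li and Zhong \cite{LZ23} showed how dimension expanders give constantly many linear maps, one of which condenses a given subspace. We stack such maps greedily, and then combine the candidates using the curve merger of \cite{DW11,DKSS13}. The merger is analyzed with a few Frobenius conjugates of its output, in the spirit of \cite{GUV09,Che10}. As in \cite{GK16,CDG26}, rank loss is bounded by the vanishing order of a determinant. The number of mixers depends on neither the dimension nor the field.

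\paragraph{The network.} A mixer misplaces a constant fraction of the marks. Ajtai, Koml\'os and Szemer\'edi \cite{AKS83} showed how to sort exactly with approximate halvers, by pulling misplaced items back while the sorting continues. As in selection networks \cite{Pip91}, we need this around one threshold only. We keep a shrinking central window, flanked by intervals of geometrically growing length. Each step mixes the window and moves the misplaced marks of the outer intervals towards it.

All intervals in a step use the same seed, which suffices because we track a single weighted sum of errors. A step that fails with probability $\delta$ therefore costs $O(\log(1/\delta))$ random bits. After $O(\log N)$ steps, all misplaced marks lie in a tiny window, which we finish by enumeration. Constant $\delta$ gives the disperser, and $\delta\approx1/\log N$ gives the extractor. Stopping after $O(\log(1/\gamma))$ steps, with $\delta=\gamma^2$, gives the design.

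\section{Preliminaries}

Logarithms are in base $2$ unless stated otherwise, and $\pi_x$ is the projection onto the first $x$ coordinates. For a linear map $E$ and a subspace $W$, put
\[
\loss(E,W)=\dim(W\cap\ker E)=\dim W-\dim EW.
\]
The loss is monotone in $W$, and $\loss(E'E,W)=\loss(E,W)+\loss(E',EW)$.

A matrix $E$ over $K=\FF_{q^\ell}$ with $r$ rows defines an $\FF_q$-linear map $\FF_q^k\to K^r\cong\FF_q^{\ell r}$. Its loss on $W$ is at most the loss of $E$ on the $K$-span of $W$, which has the same dimension as $W$. We call this \emph{extending scalars}.

For $W\le V_1\oplus\dots\oplus V_b$, the \emph{$l$-th piece} $W_l$ is the projection to $V_l$ of the vectors of $W$ whose first $l-1$ components vanish. The dimensions of the pieces sum to $\dim W$. The $l$-th piece of $W\cap\ker(E_1\oplus\dots\oplus E_b)$ lies in $W_l\cap\ker E_l$, so
\begin{equation}\label{eq:pieces}
\loss(E_1\oplus\dots\oplus E_b,W)\le\sum_l\loss(E_l,W_l).
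\end{equation}

Besides \eqref{eq:cdg}, we use three known results.

\begin{theorem}[Dimension expanders {\cite{BY13,DS11}}]\label{thm:BY}
There are absolute constants $D_0$ and $c>0$ such that, for every field $\FF$ and every $b$, there are explicit $T_1,\dots,T_{D_0}\in\FF^{b\times b}$ with $\dim\sum_iT_iU\ge(1+c)\dim U$ for all $U\le\FF^b$ of dimension at most $b/2$.
\end{theorem}

The cited construction applies to all large $b$. For the finitely many other values, take all matrices with a single nonzero entry, equal to $1$.

\begin{theorem}[{\cite[Theorem~3.8]{CDG26}}]\label{thm:AGPV}
Let $b\ge7$ be a prime power, and let $\kappa$ be a positive genus of the Garcia--Stichtenoth tower over $\FF_{b^2}$. For every $1\le r\le\kappa$ there is an explicit collection of at least $(b-1)\kappa$ matrices $C_i\in\FF_{b^2}^{r\times\kappa}$ with $\sum_i\loss(C_i,W)\le6\kappa\dim W$ whenever $\dim W\le r$.
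\end{theorem}

By the genus formula \cite[Section~2]{CDG26}, the smallest positive genus is $(b-1)^2$, and consecutive positive genera differ by a factor of at most $b+1$.

\begin{theorem}[{\cite[Theorem~4.1]{FS12}}]\label{thm:FS}
Let $\omega\in K^\times$ have order at least $m$, and let $E_\alpha=((\omega^i\alpha)^j)_{0\le i<r,\,0\le j<m}$. For every $r$-dimensional $W\le K^m$, at most $rm$ elements $\alpha\in K$ have $\loss(E_\alpha,W)>0$.
\end{theorem}

\subsection{Reducing the ambient dimension}

\begin{lemma}[Outer condensers]\label{lem:outer}
Let $q$ be a prime power, $1\le r\le k$ and $0<\delta\le1/2$.
\begin{enumerate}
\item There are integers $n=O(q^2k/\delta^3)$ and $\ell=O(\log(1/\delta))$, neither depending on $r$, and explicit $C_1,\dots,C_n\in\FF_q^{\ell r\times k}$ such that $\EE_i\loss(C_i,W)\le\delta\dim W$ whenever $\dim W\le r$.
\item There is an explicit collection of $k(r/\delta)^{O(1)}$ matrices in $\FF_q^{m\times k}$, where $r\le m\le(r/\delta)^{O(1)}$, such that $\Pr_C[\loss(C,W)>0]\le\delta$ whenever $\dim W=r$.
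\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, let $b$ be the least power of $q$ that is at least $7/\delta$, and write $b^2=q^\ell$. Let $\kappa$ be the least genus that is at least $k$, so $\kappa\le b^2k$. Keep $n=\lceil6\kappa/\delta\rceil\le(b-1)\kappa$ of the matrices of Theorem~\ref{thm:AGPV}, restrict them to $k$ coordinates, and extend scalars.

For the second part, if $q\le13r/\delta$, apply the first part with error $\delta/r$ and use Markov's inequality. Now let $q>13r/\delta$. If $k<(q-1)^2$, apply Theorem~\ref{thm:FS} over $\FF_{q^4}$ with $\lceil rk/\delta\rceil$ values of $\alpha$.

Otherwise let $\kappa\ge(q-1)^2\ge r$ be the largest genus over $\FF_{q^2}$ that is at most $k$. Split the coordinates into $a=\lceil k/\kappa\rceil\le q+1$ blocks of length $\kappa$, padding with zeros. Keep $\lceil12\kappa r/\delta\rceil\le(q-1)\kappa$ of the matrices of Theorem~\ref{thm:AGPV}, and apply the same matrix to every block. By \eqref{eq:pieces}, the total loss is at most $6\kappa r$. Thus the resulting map into $\FF_{q^2}^{ar}$ is injective on the span of $W$ with probability at least $1-\delta/2$. Follow it by Theorem~\ref{thm:FS} over $\FF_{q^4}$, with $\lceil2ar^2/\delta\rceil\le q^4$ values of $\alpha$. Since $a\kappa\le2k$, this gives $O(r^3k/\delta^2)$ maps into $\FF_q^{4r}$.
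\end{proof}

\section{Mixers from Dimension Expanders}

\subsection{A constant number of candidates}

The halving step in the next proof follows the somewhere condenser of Li and Zhong \cite[Section~3]{LZ23}. We include the argument because we need it at all densities and over all fields.

\begin{lemma}\label{lem:somewhere}
For every $0<\beta\le1/5$ there is an integer $D$ with the following property. For every field $\FF$ and every $m\ge D$, there are explicit $F_1,\dots,F_D\in\FF^{m\times m}$ such that for every $U\le\FF^m$ and every integer $x\in[m/5,m]$, some $j$ satisfies
\[
\dim\pi_xF_jU\ge(1-2\beta)\min\{x,\dim U\}.
\]
\end{lemma}

\begin{proof}
\emph{Expansion at all densities.} Let $\mathcal T$ consist of the identity on $\FF^b$, the matrices of Theorem~\ref{thm:BY}, and their transposes. For $Y\le\FF^b$ put $Y'=\sum_{T\in\mathcal T}TY\supseteq Y$. If $\dim Y\le b/2$, then $\dim Y'\ge(1+c)\dim Y$. Otherwise $(Y')^\perp$ has dimension less than $b/2$, and every $T\in\mathcal T$ maps it into $Y^\perp$. Hence $(1+c)(b-\dim Y')\le b-\dim Y$. In both cases some $T\in\mathcal T$ satisfies
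\begin{equation}\label{eq:expand}
\dim(Y+TY)-\dim Y\ge c_1\min\{\dim Y,\,b-\dim Y\},\qquad c_1=\frac c{(1+c)(2D_0+1)}.
\end{equation}

\emph{Halving.} Let $W\le\FF^b\oplus\FF^b$ have dimension $u$. Consider the maps sending $(v,v')$ to $v$, to $v'$, and to $v+Tv'$ for $T\in\mathcal T$. Let $\rho$ be the largest of their ranks on $W$. Put $X=\{v:(v,0)\in W\}$ and $Y=\{v':(0,v')\in W\}$. Both have dimension between $u-\rho$ and $\rho$, and $\dim(X+TY)\le\rho$ for all $T\in\mathcal T$. Therefore
\[
\dim(Y+TY)\le\dim(X+Y)+\dim(X+TY)-\dim X\le3\rho-u.
\]
With \eqref{eq:expand}, this gives $c_1\min\{u-\rho,b-\rho\}\le4\rho-2u$. In terms of the densities $\sigma=u/(2b)$ and $\sigma'=\rho/b$, it reads
\[
\sigma'\ge\sigma+c_2\min\{\sigma,1-\sigma\},\qquad c_2=\frac{c_1}{4+c_1}.
\]
So the best map does not decrease the density, and multiplies it by at least $1+c_2\beta$ if it is at most $1-\beta$.

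Fix a constant $j_0$ with $(1+c_2\beta)^{j_0}\ge20/\beta$. Assume $m\ge2^{j_0}$, and now put $b=\lceil m/2^{j_0}\rceil$. Then $b2^{j_0}\le2m$ and $b\le\beta m/10$. Pad $\FF^m$ to length $b2^{j_0}$, and let $\mathcal G\subseteq\FF^{b\times m}$ consist of all compositions of $j_0$ halving maps. Its size depends only on $\beta$. For every $U'\le\FF^m$, some $G\in\mathcal G$ satisfies
\begin{equation}\label{eq:G}
\dim GU'\ge b\min\Bigl\{1-\beta,\ \frac{10\dim U'}{\beta m}\Bigr\}.
\end{equation}

\emph{Stacking.} Let the $F_j$ be all stacks of $2^{j_0}$ members of $\mathcal G$, truncated to $m$ rows. Their number $D\ge2^{j_0}$ depends only on $\beta$. Given $U$ and $x$, put $\mu=\min\{x,\dim U\}$ and $l=\lfloor x/b\rfloor$. Then $lb\ge(1-\beta)x\ge m/10$. Starting from $U_0=U$, choose $G_i$ satisfying \eqref{eq:G} for $U_{i-1}$, and put $U_i=U_{i-1}\cap\ker G_i$. The stack of $G_1,\dots,G_l$ has rank $\dim U-\dim U_l$ on $U$. If $\dim U_l\le\beta\mu$, this is at least $(1-\beta)\mu$. Otherwise \eqref{eq:G} shows that it is at least
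\[
lb\min\{1-\beta,\,10\mu/m\}\ge\min\{(1-\beta)^2x,\,\mu\}\ge(1-2\beta)\mu.\qedhere
\]
\end{proof}

\subsection{Merging the candidates}

\begin{lemma}[Mixers]\label{lem:mixer}
For every $0<\eps<1$ there is a constant $C$ with the following property. For every prime power $q$ and $0<\delta\le1/2$ there is an integer $M\le\delta^{-C}$ such that, for every $m\ge C\lceil\log_q(1/\delta)\rceil$, there are explicit $g_1,\dots,g_M\in\operatorname{GL}_m(\FF_q)$ satisfying
\[
\Pr_i\bigl[\dim\pi_xg_iU<(1-\eps)\min\{x,\dim U\}\bigr]\le\delta
\]
for every $U\le\FF_q^m$ and every integer $x\in[m/4,m]$.
\end{lemma}

\begin{proof}
Take $\beta=\eps/5$ in Lemma~\ref{lem:somewhere}, and put $M_0=\lceil D/(\beta\delta)\rceil$. We choose a field $K=\FF_{q^d}$, a set of seeds $S\subseteq K$ and an integer $a\le d$. If $q\ge M_0$, take $d=a=1$ and $|S|=M_0$. Otherwise put $e=\lceil\log_qM_0\rceil$, and take $d=\lceil e/\beta\rceil$, $a=d-e+1$ and $S=K$. In both cases
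\[
a\ge(1-\beta)d,\qquad M_0q^{a-1}\le|S|\le\delta^{-O_\eps(1)},\qquad d=O_\eps(\lceil\log_q(1/\delta)\rceil).
\]
We set $M=|S|$, which does not depend on $m$, and may assume $m\ge\max\{D,4d/\beta\}$.

Group the output coordinates of each $F_j$ into consecutive $d$-tuples, so that $F_j$ becomes an $\FF_q$-linear map $\FF_q^m\to K^{\lfloor m/d\rfloor}$. Let $\lambda_1,\dots,\lambda_D\in K[Y]$ be the Lagrange polynomials of distinct points $\alpha_1,\dots,\alpha_D\in K$. For $y\in S$, define
\[
F(y)=\sum_j\lambda_j(y)F_j.
\]
View $F(y)$ as an $m\times m$ matrix over $\FF_q$, adding zero rows at the bottom. Scan its rows from the top, and replace each row that depends on the previous ones by a vector outside their span. The result $g_y$ is invertible, and $\ker\pi_xg_y\subseteq\ker\pi_xF(y)$ for all $x$. It therefore suffices to analyze $F(y)$.

Fix $U\ne0$ and $x$. Put $\mu=\min\{x,\dim U\}$ and $x'=d\lfloor x/d\rfloor$, so $x'\ge(1-\beta)x\ge m/5$. Let $A(Y)$ be the matrix over $K[Y]$ whose columns are the first $x'/d$ symbols of $F(Y)f$, as $f$ ranges over a basis of $U$. Its entries have degree less than $D$. Let $A_i(Y)$ be obtained by raising every entry to the power $q^i$.

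For $y\in K$, the stack of $A_0(y),\dots,A_{d-1}(y)$ has $K$-rank $\dim\pi_{x'}F(y)U$. Indeed, it is obtained from the $\FF_q$-matrix of this map by multiplying each group of $d$ rows by the Moore matrix of a basis of $K$, which is invertible.

By Lemma~\ref{lem:somewhere}, this rank is at least $(1-2\beta)(1-\beta)\mu$ at some point $y=\alpha_j$. At that point, let $\rho_i$ be the rank of the stack of $A_0,\dots,A_{i-1}$. Applying Frobenius shows that the stack of $A_1,\dots,A_i$ also has rank $\rho_i$. Submodularity of rank then gives $\rho_{i+1}-\rho_i\le\rho_i-\rho_{i-1}$. Since $\rho_0=0$, we obtain
\[
\rho:=\rho_a\ge(a/d)\rho_d\ge(1-4\beta)\mu.
\]
Hence the stack of $A_0(Y),\dots,A_{a-1}(Y)$ has a $\rho\times\rho$ submatrix $B(Y)$ whose determinant is a nonzero polynomial of degree at most $\rho Dq^{a-1}$.

Suppose $\dim\pi_xF(y)U<(1-\beta)\rho$. Then $B(y)$ has corank greater than $\beta\rho$. After a constant change of basis, that many columns of $B(Y)$ are divisible by $Y-y$. So $y$ is a root of $\det B$ of multiplicity greater than $\beta\rho$. There are at most $Dq^{a-1}/\beta\le\delta|S|$ such roots. Every other seed gives rank at least $(1-\beta)\rho\ge(1-\eps)\mu$.
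\end{proof}

We also need the mirror image of a mixer. Let $J$ reverse the order of the coordinates, and put $g_i^*=((Jg_i)^{-1})^{\mathsf T}$. Then $(g_i^*U)^\perp=Jg_iU^\perp$. Computing the dimension of the part of this space supported on the first $m-x$ coordinates gives
\begin{equation}\label{eq:dual}
(m-x)-\dim\pi_{m-x}g_i^*U=\loss(\pi_xg_i,U^\perp).
\end{equation}

\section{A Selection Network for Subspaces}

\subsection{Construction framework}

Fix $0<\delta\le1/2$. We use the mixers of Lemma~\ref{lem:mixer} with $\eps=1/100$ and error $\delta'=\delta/102$. Their number is $M=\delta^{-O(1)}$. Let $w_0$ be the least power of two such that $w_0\ge4\lceil\log_q(1/\delta)\rceil$ and the mixers exist in every dimension $m\ge w_0$. Thus $w_0=O(\lceil\log_q(1/\delta)\rceil)$.

Let $N$ be a power of two, and index the coordinates of $\FF_q^{2N}$ by the integers in $(-N,N]$. For a subspace $W$, let $h(x)$ be the dimension of its projection to $(-N,x]$. For $0\le y\le N$, define
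\[
L(y)=N-y-h(-y),\qquad R(y)=\dim W-h(y),\qquad\Delta(y)=L(y)+R(y).
\]
In the language of the introduction, $L(y)$ counts the zeros to the left of the window $(-y,y]$, and $R(y)$ counts the ones to its right. Both are nonnegative and vanish at $y=N$. We put $\Delta(y)=0$ for $y>N$, and use the potential
\[
\Phi(y)=\sum_{l\ge0}(4^ly)^2\,\Delta(4^ly).
\]

\begin{definition}[Step]
Let $y$ be a power of two with $w_0\le y\le N$. The \emph{step of radius $y$} with seed $i\in[M]$ is the block-diagonal matrix that acts
\begin{itemize}
\item as $g_i$ on the central block $(-y,y]$;
\item as $g_i$ on the right block $(z,4z]$ and as $g_i^*$ on the left block $(-4z,-z]$, for each $z\in\{y,4y,16y,\dots\}$ with $4z\le N$;
\item as the identity on all other coordinates.
\end{itemize}
Here $g_i$ is the $i$-th mixer in the dimension of the block.
\end{definition}

We write $h',L',R',\Delta',\Phi'$ for the quantities of the image of $W$ under a step. Consider a block $(a,b]$ on which the step acts as $g$, and let $U$ be the corresponding piece of $W$. The step preserves the space of vectors that vanish on $(-N,a]$. Hence
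\begin{equation}\label{eq:block}
\dim U=h(b)-h(a),\qquad h'(a+x)=h(a)+\dim\pi_xgU\quad(0\le x\le b-a).
\end{equation}

\subsection{The effect of the steps}

\begin{lemma}[One step]\label{lem:step}
Suppose that $N-y/4\le\dim W\le N$ and $\Phi(y)\le y^3/4$. With probability at least $1-\delta$ over its seed, the step of radius $y$ satisfies both
\[
\Phi'(2y)\le\frac{\Phi(y)}3\qquad\text{and}\qquad\Phi'(y/2)\le\frac{\Phi(y)}3+\frac{y^3}{200}.
\]
\end{lemma}

\begin{proof}
The hypothesis gives $\Delta(z)\le z/4$ for each $z=4^ly$. If $4z>N$, then $2z\ge N$ and $\Delta'(2z)=0$.

\emph{Outer blocks.} Let $4z\le N$. For the right block $I=(z,4z]$, let $U_I$ be its piece. By \eqref{eq:block},
\[
\dim U_I=R(z)-R(4z),\qquad R'(2z)=R(4z)+\loss(\pi_zg_i,U_I).
\]
For the left block $I=(-4z,-z]$, let $U_I$ be the orthogonal complement of its piece in $\FF_q^{3z}$. By \eqref{eq:block} and \eqref{eq:dual},
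\[
\dim U_I=L(z)-L(4z),\qquad L'(2z)=L(4z)+\loss(\pi_zg_i,U_I).
\]
In both cases $\dim U_I\le z$, and the block has length $3z$. Say that $I$ \emph{fails} if $\loss(\pi_zg_i,U_I)>\eps\dim U_I$. By Lemma~\ref{lem:mixer}, each block fails with probability at most $\delta'$.

Give $I$ the weight $(2z)^2\dim U_I$. The total weight is at most $4\Phi(y)$. By Markov's inequality, the failing blocks have weight at most $4\eps\Phi(y)$, except with probability $\delta'/\eps=100\delta'$. A failing block loses at most $\dim U_I$, so in this event
\[
\sum_I(2z)^2\loss(\pi_zg_i,U_I)\le8\eps\Phi(y).
\]
Since $1/4+8\eps\le1/3$, we conclude that
\begin{equation}\label{eq:outer}
\Phi'(2y)\le\sum_{z=y,4y,\dots}(2z)^2\Delta(4z)+8\eps\Phi(y)
=\frac{\Phi(y)-y^2\Delta(y)}4+8\eps\Phi(y)\le\frac{\Phi(y)}3-\frac{y^2\Delta(y)}4.
\end{equation}

\emph{The central block.} Its piece $U$ has dimension
\[
u=y-(N-\dim W)-R(y)+L(y)\in[y/2,\,5y/4].
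\]
Except with probability $2\delta'$, we have both $\dim\pi_{y/2}g_iU\ge(1-\eps)y/2$ and $\dim\pi_{3y/2}g_iU\ge(1-\eps)u$. Then \eqref{eq:block} gives
\[
L'(y/2)\le L(y)+\eps y/2,\qquad R'(y/2)\le R(y)+\eps u.
\]
Hence $\Delta'(y/2)\le\Delta(y)+2\eps y$. Together with \eqref{eq:outer},
\[
\Phi'(y/2)=\frac{y^2}4\Delta'(y/2)+\Phi'(2y)\le\frac{\Phi(y)}3+\frac{\eps y^3}2.
\]
The total failure probability is at most $102\delta'=\delta$.
\end{proof}

A step lets us double the radius at no cost, or halve it at the cost of some new errors. Doubling once and halving twice makes the errors shrink faster than the window.

\begin{proposition}\label{prop:network}
Let $w$ be a power of two with $w_0\le w\le N/2$. Each part below provides a fixed sequence of $\tau$ steps. If their seeds are independent and $N-w/4\le\dim W\le N$, then the image of $W$ satisfies the stated conclusion with probability at least $(1-\delta)^\tau$.
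\begin{enumerate}
\item $\tau\le3\log(N/w)$, and the conclusion is $\Phi(w)\le w^3/4$.
\item If $w^2\le N$, then $\tau\le3\log N$, and the conclusion is $\Delta(w^2)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:step} to each step, conditioned on the earlier seeds and on the success of the earlier steps. Initially $\Phi(N)=0$, so a step of radius $N$ gives $\Phi(N/2)\le N^3/200\le(N/2)^3/4$.

For $y=N/2,N/4,\dots,2w$ in turn, apply three steps of radii $y$, $2y$ and $y$. Starting from $\Phi(y)\le y^3/4$, they give successively
\[
\Phi(2y)\le\frac{y^3}{12},\qquad
\Phi(y)\le\frac{y^3}{36}+\frac{8y^3}{200}\le0.07y^3,\qquad
\Phi(y/2)\le\frac{0.07y^3}3+\frac{y^3}{200}\le\frac{(y/2)^3}4.
\]
In particular, the hypothesis of Lemma~\ref{lem:step} holds before every step. This proves the first part.

For the second part, continue with $\log w$ steps of radii $w,2w,\dots,w^2/2$, each time using the first inequality of Lemma~\ref{lem:step}. At the end, $w^4\Delta(w^2)\le\Phi(w^2)\le w^3/4$. Since $\Delta(w^2)$ is a nonnegative integer, it is zero.
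\end{proof}

\subsection{From the network to linear maps}

\begin{proposition}[Inner extractors]\label{prop:inner}
Let $1\le r\le m$, and let $N$ be the least power of two that is at least $\max\{m,w_0^2\}$. There are explicit collections of matrices $E\in\FF_q^{r\times m}$ as follows.
\begin{enumerate}
\item Let $w\in[w_0,N/2]$ be a power of two, and put $\tau=3\log(N/w)$. The size is at most $M^\tau$, and $\Pr[\loss(E,W)>2w]\le\tau\delta$ whenever $\dim W\le r$.
\item Put $\tau=3\log N$. The size is at most $M^\tau q^{2w_0^2}$, and whenever $\dim W=s\le r$,
\[
\EE\loss(E,W)\le(\tau+1)\delta s+\frac{q^{s-r}}{q-1}.
\]
\item Put $\tau=3\log N$ and $\sigma=\min\{q,\lceil1/\delta\rceil\}$. The size is at most $M^\tau\sigma^{2w_0^4}$, and whenever $\dim W=r$,
\[
\Pr[\loss(E,W)=0]\ge(1-\delta)^\tau\prod_{i\ge1}(1-\sigma^{-i}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Padding.} Write $\FF_q^{2N}=\FF_q^{N-r}\oplus\FF_q^m\oplus\FF_q^{N+r-m}$. For $W\le\FF_q^m$ of dimension $s$, put $W^+=\FF_q^{N-r}\oplus W\oplus0$, which has dimension $N-r+s$. Given $E^+\in\FF_q^{N\times2N}$, choose $P\in\FF_q^{r\times N}$ of rank $r$ that annihilates the first $N-r$ columns of $E^+$. Let $E$ be the restriction of $PE^+$ to the middle summand. Then $EW=PE^+W^+$ and $\dim\ker P=N-r$, so
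\begin{equation}\label{eq:pad}
\loss(E,W)\le\loss(E^+,W^+).
\end{equation}
It remains to construct the matrices $E^+$. Below, $g$ is the product of the steps of Proposition~\ref{prop:network}.

\emph{Part 1.} Use the first sequence of steps, and put $E^+=\pi_Ng$. Extend $W^+$ to a subspace $W'$ of dimension $N$. If the steps succeed on $W'$, then $\loss(E^+,W')=R(0)\le w+R(w)\le5w/4$.

\emph{Parts 2 and 3.} Use the second sequence with $w=w_0$, and put $v=w_0^2$. Choose a matrix $Q\in\FF_q^{v\times2v}$ independently, as specified below. The map $E^+$ applies $g$, and outputs the coordinates in $(-N,-v]$ together with $Q$ applied to the window $(-v,v]$.

Let $\nu=\min\{r-s,w_0/4\}$, and extend $W^+$ to a subspace $W'$ of dimension $N-\nu$. Suppose that the steps succeed on $W'$, and let $Z$ be the piece of $gW'$ in the window. Since $L(v)=R(v)=0$, we have $\dim Z=v-\nu$, and the piece to the right of the window is zero. By \eqref{eq:pieces},
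\[
\loss(E^+,W')\le\loss(Q,Z).
\]

For part 2, identify the window with $\FF_{q^{2v}}$. Let $Q$ multiply by a uniformly random field element and keep $v$ coordinates. Each nonzero vector lies in $\ker Q$ with probability $q^{-v}$, so
\[
\EE\loss(Q,Z)\le\frac{\EE|Z\cap\ker Q|-1}{q-1}\le\frac{q^{-\nu}}{q-1}\le\frac{q^{s-r}}{q-1}+\delta.
\]
The last inequality uses $q^{-w_0/4}\le\delta$. The steps fail with probability at most $\tau\delta$, and even then $\loss(E,W)\le s$. This proves the bound for $s\ge1$, and the case $s=0$ is trivial.

For part 3 we have $\nu=0$. Choose the entries of $Q$ independently from a fixed subset of $\FF_q$ of size $\sigma$. A row then lies in a given subspace of codimension $i$ with probability at most $\sigma^{-i}$. The map $Q$ is injective on $Z$ if each row avoids the span of $Z^\perp$ and the earlier rows. These spans have codimensions $v,v-1,\dots,1$, which gives the claim.
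\end{proof}

\section{Subspace Designs and Their Consequences}

\subsection{Subspace designs over arbitrary finite fields}

\begin{proof}[Proof of Theorem~\ref{thm:design}]
We construct matrices with $r$ rows and take their kernels. The case $k=1$ is trivial. If $q\ge2/\gamma$, the result follows from \eqref{eq:cdg} with $\gamma/2$ in place of $\gamma$. So assume $q<2/\gamma$. After dividing $\gamma$ by a constant, we may assume that it is small, and it suffices to prove the bound with $6\gamma$ in place of $\gamma$.

Apply Lemma~\ref{lem:outer}(1) with error $\gamma$. This gives $n_0=k\gamma^{-O(1)}$ maps $C_i$ into $\FF_q^m$, where $m=\ell r$. We use the network with $\delta=\gamma^2$. Then $M=\gamma^{-O(1)}$ and $w_0=O(\log_q(1/\gamma))$. Since $\gamma$ is small, $\ell$ and $w_0$ are at most $1/\gamma$.

\emph{The case $r\le\gamma^{-5}$.} Take all products $EC_i$, with $E$ from Proposition~\ref{prop:inner}(2). Here $\tau=O(\log(1/\gamma))$, so $(\tau+1)\delta\le\gamma$. Since $\dim C_iW\le s$, the expected loss is at most $2\gamma s+q^{s-r}/(q-1)$. The number of maps is at most $n_0M^\tau q^{2w_0^2}=k\cdot2^{O(\log^2(1/\gamma))}$.

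\emph{The case $r>\gamma^{-5}$.} We stop the network early, and reserve a few rows for subspaces of small dimension. Put $r_1=\lceil\gamma^2r\rceil$ and $r_2=r-\ell r_1\ge(1-2\gamma)r$. Let $C'_1,\dots,C'_{n_0}$ be the maps of Lemma~\ref{lem:outer}(1) with error $\gamma$ and rank $r_1$. Let $w$ be the largest power of two that is at most $\gamma^3r$, so $w\ge w_0$. Take $E\in\FF_q^{r_2\times m}$ from Proposition~\ref{prop:inner}(1). Here $N\le2\ell r$, so again $\tau=O(\log(1/\gamma))$ and $\tau\delta\le\gamma$. Our matrices are
\[
\begin{pmatrix}C'_i\\ EC_i\end{pmatrix}\in\FF_q^{r\times k}.
\]
There are at most $n_0M^\tau=k\cdot2^{O(\log^2(1/\gamma))}$ of them.

If $s\le r_1$, the upper part alone has expected loss at most $\gamma s$. Otherwise $s>\gamma^2r$, and we use the lower part. The expected loss of $C_i$ is at most $\gamma s$. The space $C_iW$ has a subspace of dimension at most $r_2$ and codimension at most $\max\{0,s-r_2\}\le2\gamma s$. On that subspace, the expected loss of $E$ is at most $2w+\tau\delta s\le3\gamma s$. The total is at most $6\gamma s$.

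In both cases, the matrices are computed from explicit ingredients by linear algebra.
\end{proof}

\subsection{Rank condensers and extractors}

\begin{corollary}[Lossy rank condensers]\label{cor:lossy}
Let $\eps,\delta\in(0,1]$ and $1\le r\le k$ satisfy $\eps\delta r\ge2/(q-1)$. There is an explicit $(r,\eps,\delta)$-lossy rank condenser in $\FF_q^{r\times k}$ of size $q^3k\cdot2^{O(\log^2(2/(\eps\delta)))}$.
\end{corollary}

\begin{proof}
Take $\gamma=\eps\delta/2$ in Theorem~\ref{thm:design}. The expected loss is at most $\eps\delta r$, and Markov's inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lossless}]
For $0<\delta\le1/2$, compose the maps of Lemma~\ref{lem:outer}(2) with those of Proposition~\ref{prop:inner}(3). Here $N\le(r/\delta)^{O(1)}$ and $w_0=O(\log(1/\delta))$. The resulting collection has size at most
\[
k\cdot\delta^{-O(\log(r/\delta))}\cdot2^{O(\log^5(1/\delta))}.
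\]
For an absolute constant $C$, a random member is injective on a given $r$-dimensional subspace with probability at least
\begin{equation}\label{eq:success}
(1-\delta)^{C\log(r/\delta)}\prod_{i\ge1}(1-\sigma^{-i}),\qquad\sigma=\min\{q,\lceil1/\delta\rceil\}.
\end{equation}

For the disperser, take $\delta=1/2$. The size is $k(2r)^{O(1)}$, and \eqref{eq:success} is positive.

For the extractor, take $\delta=c_\eta/\log(2r)$. We choose $c_\eta>0$ so small that $C\delta\log(r/\delta)\le\eta/2$ and $2\delta\le\eta/2$ for all $r$. The infinite product in \eqref{eq:success} equals $p_q$ if $\sigma=q$. Otherwise it is at least $1-1/(\sigma-1)\ge1-2\delta$. So \eqref{eq:success} is at least $p_q-\eta$. The size bound follows from $\log(1/\delta)=O_\eta(\log\log4r)$.
\end{proof}

\subsection{Strong blocking sets over arbitrary finite fields}\label{sec:blocking}

A set $B$ of points of $\operatorname{PG}(k-1,q)$ is a \emph{strong $s$-blocking set} if every subspace of codimension $s$ is spanned by the points of $B$ that it contains. We use the reduction of Fancsali and Sziklai \cite{FS16}; see also \cite[Lemma~6.1]{GRSZ26}.

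\begin{corollary}\label{cor:blocking}
For every prime power $q$ and all $1\le s<k$, there is an explicit strong $s$-blocking set in $\operatorname{PG}(k-1,q)$ of size $(2s)^{O(1)}kq^s$.
\end{corollary}

\begin{proof}
Take the $(s+1)$-lossless rank disperser of Theorem~\ref{thm:lossless}, and let $B$ be the union of the projectivized row spaces of its members. Each member contributes at most $2q^s$ points. Suppose that $\Sigma\le\FF_q^k$ has codimension $s$, and that the points of $B$ in $\Sigma$ lie in a hyperplane $\Sigma'$ of $\Sigma$. Some member is injective on $(\Sigma')^\perp$, so its row space is a complement of $\Sigma'$. This row space contains a point of $\Sigma$ outside $\Sigma'$, a contradiction.
\end{proof}

\paragraph{Comparison with previous results.} Every strong $s$-blocking set has at least $(k-s)q^s$ points; see \cite[Section~1]{GRSZ26}. Since $k\le(s+1)(k-s)$, Corollary~\ref{cor:blocking} is within a factor $(2s)^{O(1)}$ of optimal for all parameters. Table~\ref{tab:blocking} lists the previous bounds. For fixed $q$, we replace an overhead exponential in $s$ by a polynomial one. For large non-prime $q$ and suitable $k$, the bound of \cite{GRSZ26} remains better by a polynomial factor in $s$.

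\begin{table}[htbp]
\centering
\caption{Explicit strong $s$-blocking sets in $\operatorname{PG}(k-1,q)$. The starred bounds hold for infinitely many $k$, and for all $k$ with an extra factor $O(q)$.}
\label{tab:blocking}
\smallskip
\begin{tabular}{lll}
\toprule
Reference & Field size & Size\\
\midrule
\cite{GRSZ26}$^*$ & non-prime $q\ge\poly(s)$ & $O(s(k-s)q^s)$\\
\cite{GRSZ26}$^*$ & prime $q\ge\poly(s)$ & $(2s)^{O(\log2s)}(k-s)q^s$\\
\cite{GRSZ26} & every $q$ & $kq^{(2+o_{qs}(1))s}$\\
\cite{CDG26} & $q>s+1$ & $O(s^5kq^{s+8})$\\
\midrule
Corollary~\ref{cor:blocking} & every $q$ & $(2s)^{O(1)}kq^s$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Universal sets}\label{sec:universal}

A subset of $\{0,1\}^m$ is \emph{$(m,s)$-universal} if its projection to any $s$ coordinates is all of $\{0,1\}^s$. Random sets of size $O(2^ss\log m)$ have this property. The best previous explicit bound that we know of is $2^ss^{O(\log s)}\log m$ \cite{NSS95}.

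\begin{corollary}
For all $2\le s\le m$, there is an explicit $(m,s)$-universal set of size $2^ss^{O(1)}\log m$.
\end{corollary}

\begin{proof}
Let $d=\lceil\log(m+1)\rceil$, and choose distinct nonzero $\alpha_1,\dots,\alpha_m\in\FF_{2^d}$. View $f_i=(\alpha_i,\alpha_i^2,\dots,\alpha_i^s)$ as a vector in $\FF_2^{sd}$. Any $s$ of these vectors are linearly independent. Let $\mathcal E\subseteq\FF_2^{s\times sd}$ be the $s$-lossless rank disperser of Theorem~\ref{thm:lossless}, and take the strings
\[
\bigl(\langle u,Ef_1\rangle,\dots,\langle u,Ef_m\rangle\bigr),\qquad E\in\mathcal E,\ u\in\FF_2^s.
\]
For any $s$ indices, some $E$ maps the corresponding vectors $f_i$ to a basis of $\FF_2^s$. As $u$ varies, every pattern appears on these indices.
\end{proof}

\end{document}
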